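\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\ep{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GW}{GW}
\def\pt{\mathrm{pt}}

\begin{document}

\title[The closing lemma via symmetric products]
{The $C^\infty$ closing lemma for Hamiltonian surface maps via symmetric products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, in every genus, of the $C^\infty$ closing lemma of Asaoka and Irie for Hamiltonian diffeomorphisms of closed surfaces.
It needs neither Seiberg--Witten theory nor a Weyl law, and relies instead on the ordinary spectral invariants of a closed monotone symplectic manifold, a symmetric product of the surface.
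The main step is an explicit smoothing, by which the isotopy induced on the symmetric product becomes a uniform limit of smooth Hamiltonian isotopies.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a short proof of the closing lemma of Asaoka and Irie \cite{AI}.
We begin with our conventions.
On a closed symplectic manifold $(M,\Omega)$, a function $f$ determines a vector field $X_f$ through $\Omega(X_f,\,\cdot\,)=-df$.
A Hamiltonian $H\in C^\infty([0,1]\times M)$ generates the isotopy $\ph^t_H$ which starts at the identity and has velocity $X_{H_t}$, where $H_t:=H(t,\,\cdot\,)$.
If $H$ does not depend on time, we allow all $t\in\R$.
The maps $\ph^1_H$ form the group $\Ham(M,\Omega)$, which carries the $C^\infty$ topology.

\begin{thm}[\cite{AI}]\label{main}
Let $\omega$ be an area form on a closed oriented surface $S$, and let $U\subset S$ be open and nonempty.
Then every $\ph\in\Ham(S,\omega)$ is the $C^\infty$ limit of a sequence of maps $\ph_j\in\Ham(S,\omega)$, each of which has a periodic point in $U$.
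\end{thm}

Our perturbations are supported in $U$, and the proof also bounds the period (Remark \ref{period}).

\begin{rem}[Historical remarks]
In the $C^1$ topology the theorem is due to Pugh and Robinson \cite{PR}.
The proof in \cite{AI} uses KAM circles and Birkhoff normal forms to reduce Theorem \ref{main} to Irie's closing lemma for Reeb flows \cite{Irie}, which rests on the Weyl law in embedded contact homology \cite{CGHR}.
Cristofaro-Gardiner--Prasad--Zhang \cite{CGPZ} and Edtmair--Hutchings \cite{EH} gave proofs by periodic Floer homology (PFH).
Their results also cover non-Hamiltonian maps, which we do not treat.
All of these proofs depend on Seiberg--Witten theory.

Two later proofs are the closest to ours.
Edtmair \cite{Edtmair} replaces PFH by invariants defined directly from punctured holomorphic curves in dimension four.
He needs no Floer homology, but he uses neck stretching, the relative adjunction formula, writhe bounds and, in positive genus, Taubes's theorem equating Seiberg--Witten and Gromov invariants.
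He expresses the hope that the last ingredient can be avoided.
Mak, Seyfaddini and Smith \cite{MSS} treat the two-sphere.
They regard its symmetric products as orbifolds, and derive a Weyl law from bulk-deformed Hamiltonian and Lagrangian orbifold Floer theory.
We know of no earlier proof in positive genus which is free of Seiberg--Witten theory.
\end{rem}

A fixed point of the map induced by $\ph$ on the symmetric product $M=S^d/\mathfrak S_d$ is a union of periodic orbits of $\ph$.
We find such fixed points by classical Floer theory on the smooth manifold $M$.
Symmetric products have been applied to Hamiltonian dynamics in \cite{MakSmith, PS, CGHMSS, MSS}, and their Floer homology has long been expected to be a model for PFH (see \cite{Usher}).

Section 2 proves a fixed point lemma on $M$.
The argument adapts the spectral gap method of \cite{EH}, with quantum multiplication by a hypersurface in place of the $U$-map of PFH.
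It also uses the observation of \cite{Irie} that spectral invariants stay constant as long as no orbit meets the perturbation; compare \cite{CS} in the Hamiltonian setting.

Section 3 deals with the fact that the induced map on $M$ is in general not smooth where points collide.
Smoothings of the symplectic form which agree with it away from the collisions are known \cite{Perutz}.
We need to control the dynamics at the collisions as well, and this is the new part of the proof.

Section 4 combines the two results to prove Theorem \ref{main}.

\section{Fixed points on symmetric products}

In Sections 2 and 3, $S$ is a closed connected Riemann surface of genus $g$, and $d>2g$ is a fixed integer.
Let $M:=S^d/\mathfrak S_d$ be the space of effective divisors $D=z_1+\dots+z_d$, and put
\[
N:=d-g+1,\qquad \Sigma_p:=\{D\in M\mid p\in D\}\quad(p\in S).
\]
We recall some classical facts (\cite{ACGH} Chapter VII, Section 2).
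The space $M$ is a projective manifold, the Abel--Jacobi map makes it a holomorphic $\C P^{N-1}$-bundle over a complex torus of dimension $g$, and $\Sigma_p$ is a subbundle of hyperplanes.
Hence $\pi_2(M)\cong\Z$ is generated by the class $\ell$ of a line in a fiber, with $\Sigma_p\cdot\ell=1$ and $c_1(\ell)=N$.
In particular, every K\"ahler form $\Omega$ on $M$ is monotone, that is, $[\Omega]$ is a positive multiple of $c_1$ on $\pi_2(M)$.

The result of this section is the following.

\begin{lem}\label{fixed}
Let $\Omega$ be a K\"ahler form on $M$, let $A:=\int_\ell\Omega$, and let $A/N<\delta<A/2$.
Suppose that a smooth function $G:M\to[0,\delta]$ satisfies:
\begin{enumerate}
\item $G\equiv\delta$ on $\Sigma_p$ for some $p\in S$.
\item For $0<s\le1$, the map $\ph_G^{-s}$ has no fixed point in $\{0<G<\delta\}$.
\end{enumerate}
Then for every $F\in C^\infty([0,1]\times M)$ there is $s\in[0,1]$ such that $\ph^1_F\circ\ph_G^{-s}$ has a fixed point in $\{G>0\}$.
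\end{lem}

We first state what we quote from Floer theory.
The quantum homology of $M$ is $QH:=H_*(M;\Q)\otimes\Q((q))$.
For $a,a'\in H_*(M;\Q)$ the product is $a*a'=\sum_{j\ge0}(a*a')_j\,q^j$, where the intersection number of $(a*a')_j$ with a class $b$ is the genus zero Gromov--Witten invariant $\GW_{j\ell}(a,a',b)$.
The term $j=0$ is the intersection product.

For a Hamiltonian $K$ on $M$, let $\Spec(K)$ be the set of actions
\[
\int_0^1K_t(\gamma(t))\,dt-\int_{\Gamma}\Omega,
\]
where $\gamma(t)=\ph^t_K(D)$, $0\le t\le 1$, is a contractible loop and $\Gamma$ is a disk bounding it.
The Hamiltonian $(K\#K')_t:=K_t+K'_t\circ(\ph^t_K)^{-1}$ generates $\ph^t_K\circ\ph^t_{K'}$.
Each $a\in QH\setminus\{0\}$ has a \emph{spectral invariant} $c(a,K)\in\R$, and the following hold.
\begin{enumerate}
\item[(a)] $|c(a,K)-c(a,K')|\le\max|K-K'|$.
\item[(b)] $c(a,K)\in\Spec(K)$, and $\Spec(K)$ has Lebesgue measure zero.
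\item[(c)] $c(a*a',K\#K')\le c(a,K)+c(a',K')$ if $a*a'\ne0$.
\item[(d)] $c(qa,K)=c(a,K)-A$.
\item[(e)] Let $a\in H_*(M;\Q)\setminus\{0\}$, and let $f$ be a Morse function. For all sufficiently small $s\ge0$ we have $c(a,sf)=s\inf_C\max_Cf$, where $C$ runs over the cycles representing $a$. In particular $c(a,0)=0$.
\end{enumerate}
These are standard properties on any closed monotone symplectic manifold; see \cite{Oh} and \cite{MS} Chapter 12, which extend \cite{Schwarz}.
Property (e) expresses the identification of the Floer complex of a small Morse function with its Morse complex.

We need one relation in $QH$.
The quantum ring of $M$ is studied in \cite{BT}, but the relation is easy to check directly.
It corresponds to the $U$-cyclic property in \cite{EH}.

\begin{lem}\label{quantum}
The class $u:=[\Sigma_p]$ satisfies $[\pt]*u^{*N}=q\,[\pt]$.
\end{lem}
\begin{proof}
Fix a fiber $E\cong\C P^{N-1}$, and let $a_k$ be the class of a complex $k$-plane in $E$.
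It is enough to show that
\[
a_0*u=q\,a_{N-1},\qquad a_k*u=a_{k-1}\quad(1\le k\le N-1).
\]
The terms with $j=0$ are as stated, so let $j\ge1$.
For dimension reasons, $\GW_{j\ell}(a_k,u,b)$ vanishes unless $\deg b=2g-2k-2(j-1)N$.
A complex torus contains no rational curves, so every connected genus zero curve which meets $E$ lies in $E$.
If $(j,k)\ne(1,0)$, then $\deg b<2g=\operatorname{codim}_\R E$.
A generic representative of $b$ is then disjoint from $E$, and the invariant is zero.

Let $(j,k)=(1,0)$.
Lines in fibers are regular, because along such a line $TM$ is an extension of a trivial bundle by $T\C P^{N-1}$, and so has $H^1=0$.
A generic representative of $b$ meets $E$ transversally in finitely many points.
Each of them is joined to a given generic point of $E$ by exactly one line, and this line meets $\Sigma_p$ once.
Thus $\GW_\ell(a_0,u,b)=a_{N-1}\cdot b$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{fixed}}]
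We first show that
\begin{equation}\label{drop}
c(u,-G)=-\delta,
\end{equation}
by the usual argument for Hamiltonians without fast orbits (compare \cite{HZ}).
Points where $G$ equals $0$ or $\delta$ are critical points of $G$.
Hence (2) gives $\Spec(-sG)\subset\{0,-s\delta\}+A\Z$ for $0<s\le1$.
By (a) and (e) we have $|c(u,-sG)|\le s\delta$.
Since $2\delta<A$, it follows from (b) that the continuous function $c(u,-sG)/s$ on $(0,1]$ takes values in $\{0,-\delta\}$, and so it is constant.
Take a Morse function $f$ with $|f+G|\le\delta/3$.
For small $s>0$, (a), (e) and (1) give
\[
c(u,-sG)\le s\max_{\Sigma_p}f+s\delta/3\le-s\delta/3<0.
\]
This proves \eqref{drop}.

Now assume that, for every $s\in[0,1]$, all fixed points of $\ph^1_F\circ\ph_G^{-s}$ lie in $\{G=0\}$.
On this set $G$ and $X_G$ both vanish.
Thus the closed trajectories of $F\#(-sG)$, and their actions, are those of $F$.
By (a) and (b), $c(a,F\#(-sG))$ is a continuous function of $s$ with values in the null set $\Spec(F)$, so it is constant for every $a\neq0$.
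Whenever $a*u\ne0$, (c) and \eqref{drop} therefore give
\[
c(a*u,F)=c(a*u,F\#(-G))\le c(a,F)-\delta.
\]
Apply this $N$ times, starting from $a=[\pt]$.
By Lemma \ref{quantum} and (d),
\[
c([\pt],F)-A\le c([\pt],F)-N\delta,
\]
contrary to $A<N\delta$.
\end{proof}

\section{Smoothing of induced flows}

Let $\omega$ be a positive area form on $S$ with $\int_S\omega=1$.
A homeomorphism of $S$ acts on $M$ by moving each point of a divisor, and we keep the same symbol for this action.
For $f\in C^\infty(S)$ we put
\[
\bar f(z_1+\dots+z_d):=f(z_1)+\dots+f(z_d).
\]
The functions $\bar f$ are continuous and separate the points of $M$.
This section is devoted to the next lemma.

\begin{lem}\label{smooth}
For each small $\ep>0$ there are a K\"ahler form $\Omega$ on $M$ and a linear map $C^\infty(S)\to C^\infty(M)$, $f\mapsto\hat f$, given by a smooth kernel, such that the following hold as $\ep\to0$.
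\begin{enumerate}
\item[(i)] $\int_\ell\Omega\to1$.
\item[(ii)] For every $f\in C^\infty(S)$, $\hat f\to\bar f$ uniformly.
\item[(iii)] For every $H\in C^\infty([0,1]\times S)$, $\ph^t_{\hat H}(D)\to\ph^t_H(D)$ uniformly in $(t,D)\in[0,1]\times M$. Here $\ph^t_{\hat H}$ is the isotopy of $(M,\Omega)$ generated by the functions $\hat H_t$.
\end{enumerate}
\end{lem}

We suppress $\ep$ from the notation.
The letter $C$ denotes positive constants independent of $\ep$ and $D$, and $J$ denotes the complex structures.
We fix a K\"ahler form $\kappa$ on $M$, and measure lengths by $\kappa$ and $\omega$.

\subsection*{The construction}
Let $D_0=\sum m_ip_i$ with distinct points $p_i$, and take a holomorphic coordinate $z$ near each $p_i$.
A divisor near $D_0$ consists of the roots of monic polynomials $P_i$ of degrees $m_i$, whose coefficients are holomorphic coordinates on $M$.
The hypersurface $\{(D,z)\mid z\in D\}\subset M\times S$ is the zero set of a holomorphic section $\sigma$ of a line bundle, and
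\begin{equation}\label{local}
\sigma=P_i(z)\,e\quad\text{near }(D_0,p_i)
\end{equation}
for a local holomorphic frame $e$.
Choose a Hermitian metric on this bundle, with Chern connection $\nabla$ and first Chern form $\Theta$.
We use the standard regularization of the Poincar\'e--Lelong formula:
\[
\tau:=\Theta+\frac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\log(|\sigma|^2+\ep),
\qquad
r:=\sup_{D\in M}\int_{\{D\}\times S}\log\Bigl(1+\frac{\ep}{|\sigma|^2}\Bigr)\,\omega .
\]
Then $\tau$ is a smooth closed real $(1,1)$-form on $M\times S$.
By \eqref{local} and compactness, $|\sigma(D,z)|^{-2}\le C\max_i\operatorname{dist}(z,z_i)^{-2d}$ for $D=\sum z_i$.
So the last integrand is at most $\sum_i\log(1+C\ep\operatorname{dist}(z,z_i)^{-2d})$, and therefore $r\to0$ as $\ep\to0$.
Define
\[
\Omega:=\int_{z\in S}\bigl(\tau|_{M\times\{z\}}\bigr)\,\omega+\sqrt r\,\kappa,
\qquad
\hat f(D):=\int_{\{D\}\times S}f\,\tau .
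\]

The form $\Omega$ is closed and of type $(1,1)$; its positivity is checked below.
Each $\tau|_{M\times\{z\}}$ is Poincar\'e dual to $\Sigma_z$, so
\begin{equation}\label{area}
\int_\ell\Omega=1+\sqrt r\int_\ell\kappa .
\end{equation}
On $\{D\}\times S$, the Poincar\'e--Lelong formula says that $\tau$ differs from the sum of the Dirac masses at the $z_i$ by $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log(1+\ep/|\sigma|^2)$.
Hence
\begin{equation}\label{functions}
|\hat f-\bar f|\le Cr\,\|f\|_{C^2}.
\end{equation}

\subsection*{A bilinear form}
Where $\sigma\ne0$, we have $\partial\log|\sigma|^2=\nabla\sigma/\sigma$ and $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log|\sigma|^2=-\Theta$.
The chain rule gives the following formula, which holds everywhere by continuity:
\begin{equation}\label{tau}
\tau(\xi,\xi')=\rho\,\Theta(\xi,\xi')+w\,\langle\sqrt{-1}\,\nabla_\xi\sigma,\nabla_{\xi'}\sigma\rangle .
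\end{equation}
Here $\langle\ ,\ \rangle$ is the real inner product, and
\[
\rho:=\frac{\ep}{|\sigma|^2+\ep},\qquad w:=\frac{\ep}{\pi(|\sigma|^2+\ep)^2}.
\]
Fix $D=\sum z_i\in M$, and write $\int$ for integration over $\{D\}\times S$.
The inequality $y/(1+y)\le\log(1+y)$ shows that
\begin{equation}\label{small}
\int w\,|\sigma|^2\,\omega\le\int\rho\,\omega\le r .
\end{equation}

Consider the vector fields along $\{D\}\times S$ of the form $\xi=v+Z$, where $v\in T_DM$ and $Z$ is a smooth vector field on $S$.
On the space of these we define a skew form and a norm:
\begin{align*}
B(\xi,\xi')&:=\int\tau(\xi,\xi')\,\omega+\sqrt r\,\kappa(v,v'),\\
\|\xi\|^2&:=\int w\,|\nabla_\xi\sigma|^2\,\omega+\sqrt r\,\bigl(|v|^2+\max|Z|^2\bigr).
\end{align*}
By \eqref{small}, the term $\rho\,\Theta$ of \eqref{tau} contributes at most $C\sqrt r\,\|\xi\|\|\xi'\|$ to $|B(\xi,\xi')|$.
Also $\nabla_{J\xi}\sigma=\sqrt{-1}\,\nabla_\xi\sigma$, since $\sigma$ is holomorphic.
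Thus $\|J\xi\|=\|\xi\|$, and for small $\ep$ we have
\begin{equation}\label{coercive}
|B(\xi,\xi')|\le2\,\|\xi\|\|\xi'\|,\qquad B(v,Jv)\ge\tfrac12\|v\|^2\quad(v\in T_DM).
\end{equation}

The three blocks of $B$ are
\begin{equation}\label{blocks}
\begin{gathered}
B(v,v')=\Omega(v,v'),\qquad B(Z,Z')=\widehat{\omega(Z,Z')}(D),\\
B(X_f,v)=d\hat f(v).
\end{gathered}
\end{equation}
The first identity is the definition of $\Omega$; together with \eqref{coercive} it shows that $\Omega$ is K\"ahler.
The second holds because $\tau|_{\{D\}\times S}$ is a function times $\omega$.
For the third, use $d\tau=0$, Stokes' theorem and $df=-i_{X_f}\omega$:
\[
d\hat f(v)=\int f\,d(i_v\tau)=\int i_v\tau\wedge df=\int\tau(X_f,v)\,\omega .
\]
Finally, apply \eqref{tau} to $B(Z,JZ)=\widehat{|Z|^2}(D)$. With \eqref{functions} and \eqref{small} this gives
\begin{equation}\label{vertical}
\|Z\|^2\le\sum_{i=1}^d|Z(z_i)|^2+C\sqrt r\,\|Z\|_{C^2}^2 .
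\end{equation}

We can now show that $f\mapsto\hat f$ nearly preserves Poisson brackets.
The reason is that a smooth flow moves a tight cluster of points almost by a translation, and translations act holomorphically on divisors.

\begin{lem}\label{bracket}
For $H,F\in C^\infty([0,1]\times S)$, the function
$d\hat F_t(X_{\hat H_t})-\widehat{dF_t(X_{H_t})}$
tends to zero uniformly on $[0,1]\times M$ as $\ep\to0$.
\end{lem}
\begin{proof}
Given $(t,D)$, put $\xi:=X_{\hat H_t}(D)+X_{H_t}$.
By \eqref{blocks}, the value of the function at $(t,D)$ is $B(X_{F_t},\xi)$.
The norm $\|X_{F_t}\|$ is uniformly bounded by \eqref{vertical}.
In view of \eqref{coercive}, it remains to prove that $\|\xi\|\to0$ uniformly.

By \eqref{blocks}, $B(\xi,\,\cdot\,)$ vanishes on $T_DM$.
We use this as in C\'ea's lemma on Galerkin approximation.
Given $v\in T_DM$, let $v':=X_{\hat H_t}(D)-v$, so that $\xi=v'+(v+X_{H_t})$.
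Then
\[
\tfrac12\|v'\|^2\le B(v',Jv')=-B(v+X_{H_t},Jv')\le2\,\|v+X_{H_t}\|\,\|v'\|,
\]
and consequently
\begin{equation}\label{cea}
\|\xi\|\le5\,\|v+X_{H_t}\|\qquad\text{for every }v\in T_DM.
\end{equation}

By compactness, it suffices to show that $\|\xi\|\to0$ along any sequence with $\ep\to0$ and $(t,D)\to(t_0,D_0)$.
Use the coordinates of \eqref{local} at $D_0$, and let $c_i\in\C$ represent the vector $X_{H_{t_0}}(p_i)$.
Let $Z$ be a smooth vector field on $S$ which equals the constant $c_i$ near each $p_i$.
Let $Y$ be the vector field near $D_0$ whose flow sends each polynomial $P_i(z)$ to $P_i(z-sc_i)$.

Near $(D_0,p_i)$, the function $P_i(z)$ on $M\times S$ is invariant under the flow of $Y+Z$, so $\nabla_{Y+Z}\sigma=P_i(z)\nabla_{Y+Z}e$.
At the other points of $\{D_0\}\times S$ the section $\sigma$ is nonzero.
Hence $|\nabla_{Y+Z}\sigma|\le C|\sigma|$ on a neighborhood of $\{D_0\}\times S$, and \eqref{small} gives $\|Y(D)+Z\|\to0$.
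Moreover $\|X_{H_t}-Z\|\to0$ by \eqref{vertical}, because $X_{H_{t_0}}-Z$ vanishes at the points of $D_0$.
Now apply \eqref{cea} with $v=Y(D)$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{smooth}}]
We have seen that $\Omega$ is K\"ahler, and (i) and (ii) follow from \eqref{area} and \eqref{functions}.
For (iii), take $f\in C^\infty(S)$ and put $F_t:=f\circ(\ph^t_H)^{-1}$.
Then $\partial_tF_t=-dF_t(X_{H_t})$, so Lemma \ref{bracket} shows that
$\frac{d}{dt}\bigl[\hat F_t(\ph^t_{\hat H}(D))\bigr]\to0$ uniformly.
Integrating in $t$ and using \eqref{functions}, we obtain
\[
\bar f\bigl((\ph^t_H)^{-1}\circ\ph^t_{\hat H}(D)\bigr)-\bar f(D)\to0
\]
uniformly in $(t,D)$.
Since the continuous functions $\bar f$ separate the points of the compact space $M$, the maps $(\ph^t_H)^{-1}\circ\ph^t_{\hat H}$ converge to the identity, uniformly in $(t,D)$.
This implies (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}

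The map $\ph$ preserves each component of $S$, and our perturbation will be supported in a disk in $U$.
So we may suppose that $S$ is connected.
Orient $S$ by $\omega$, and choose a complex structure inducing this orientation.
Rescaling $\omega$ does not change $\Ham(S,\omega)$, so we normalize $\int_S\omega=1$.
Write $\ph=\ph^1_H$.

Take a closed Darboux disk in $U$, with center $p$ and area $\alpha$.
On it we use the coordinates $x=\pi\cdot(\text{radius})^2$ and $\theta\in\R/\Z$, so that $\omega=dx\wedge d\theta$.
Choose a smooth function $k$ on $[0,\infty)$ with
\[
-\tfrac14\le k'<0\ \text{ on }[0,\alpha),\qquad k\equiv0\ \text{ on }[\alpha,\infty).
\]
Let $h:=k(x)^2$, extended by zero to $S$.
The flow $\ph_h^{-s}$ preserves $x$ and increases $\theta$ by $2s\,k(x)|k'(x)|$.
Fix an integer $d$ and a number $\delta$ with
\begin{equation}\label{choice}
d\ge\max\{2g+5,\ 4/h(p)\},\qquad \delta:=2/d .
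\end{equation}
Then $1/N<\delta<1/2$ and $h(p)\ge2\delta$.
The following lemma will provide condition (2) of Lemma \ref{fixed}.

\begin{lem}\label{slow}
If $D\in M$ satisfies $0<\bar h(D)<2\delta$, then $\ph_h^{-s}(D)\ne D$ for $0<s\le1$.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_m$ be the points of $D$ in $\{h>0\}$, listed with multiplicity.
Then $m\ge1$, and none of them is $p$, since $h(p)\ge2\delta$.
If $\ph_h^{-s}$ fixed $D$, it would permute these points and preserve $\sum_i\theta(z_i)\in\R/\Z$.
But it increases this sum by $2s\sum_ik(x_i)|k'(x_i)|$, where $x_i:=x(z_i)$.
This number is not an integer, because the Cauchy--Schwarz inequality gives
\[
0<2s\sum_ik(x_i)|k'(x_i)|\le\frac12\sum_ik(x_i)\le\frac12\sqrt{d\cdot\bar h(D)}<1.\qedhere
\]
\end{proof}

Choose a smooth function $\chi:\R\to[0,\delta]$ such that $\chi\equiv0$ on $(-\infty,\delta/4]$, $\chi\equiv\delta$ on $[3\delta/2,\infty)$, and $0<\chi'\le1$ in between.
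With $\Omega$ and $\hat h$ as in Lemma \ref{smooth}, put $G:=\chi\circ\hat h$.
Since $\hat h$ is constant along its own flow,
\begin{equation}\label{time}
\ph_G^{-s}(D)=\ph_{\hat h}^{-s\chi'(\hat h(D))}(D).
\end{equation}

We claim that Lemma \ref{fixed} applies to $G$ for all small $\ep$.
The inequalities $A/N<\delta<A/2$ follow from (i).
Condition (1) follows from (ii), since $\bar h\ge2\delta$ on $\Sigma_p$.
Suppose that (2) fails for a sequence $\ep\to0$.
By \eqref{time}, there are then $T_\ep\in(0,1]$ and $D_\ep\in M$ with
\[
\ph_{\hat h}^{-T_\ep}(D_\ep)=D_\ep,\qquad \delta/4<\hat h(D_\ep)<3\delta/2 .
\]
After replacing $T_\ep$ by an integer multiple, we have $T_\ep\in[1/2,1]$.
By (ii) and (iii), a limit point $(T,D)$ of $(T_\ep,D_\ep)$ satisfies $\ph_h^{-T}(D)=D$ and $\delta/4\le\bar h(D)\le3\delta/2$.
This contradicts Lemma \ref{slow}, and proves the claim.

Now apply Lemma \ref{fixed} with $F=\hat H$.
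In view of \eqref{time}, for each small $\ep$ we get $s_\ep\in[0,1]$ and $D_\ep\in M$ with
\[
\ph^1_{\hat H}\circ\ph_{\hat h}^{-s_\ep}(D_\ep)=D_\ep,\qquad \hat h(D_\ep)>\delta/4 .
\]
Let $(s,D)$ be a limit point of $(s_\ep,D_\ep)$ as $\ep\to0$.
By (ii) and (iii),
\[
\ph\circ\ph_h^{-s}(D)=D,\qquad \bar h(D)\ge\delta/4 .
\]
Thus $\ph\circ\ph_h^{-s}$ permutes the points of $D$, and one of these points lies in $\{h>0\}\subset U$.
It is a periodic point, of period at most $d$.

For every integer $j\ge1$ the same argument applies with $k/j$ in place of $k$.
It yields $s_j\in[0,j^{-2}]$ such that $\ph_j:=\ph\circ\ph_h^{-s_j}\in\Ham(S,\omega)$ has a periodic point in $U$.
Since $s_j\to0$, these maps converge to $\ph$ in the $C^\infty$ topology.
\qed

\begin{rem}\label{period}
Let $0<\lambda\le1$, and apply the argument to $\sqrt\lambda\,k$.
By \eqref{choice}, for some $s\in[0,\lambda]$ the map $\ph\circ\ph_h^{-s}$ has a periodic point in $U$ of period at most $\max\{2g+5,\lceil4/(\lambda h(p))\rceil\}$.
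This bound is independent of $\ph$, and has the order $O(1/\lambda)$ obtained in \cite{EH, Edtmair}.
\end{rem}

\end{document}
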